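\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin={2.5cm,2.5cm},hmargin={2cm,2cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dgr}{d_{\mathrm{gr}}}

\title{Peeling explorations and the scaling limit\\ of planar maps with large degrees}
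\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the duals of $\alpha$-stable Boltzmann planar maps, for $\alpha\in(3/2,2)$, converge in the Gromov--Hausdorff sense once their distances are divided by $n^{1-3/(2\alpha)}$. The existence of this limit was conjectured by Budd and Curien. The limit is an explicit function of the stable carpet: one explores the carpet by steps of length $\ve$, jumps across the faces that are met, and lets $\ve$ tend to zero. The main tool is a comparison principle, according to which any two distances whose balls can be discovered by peeling are asymptotically proportional.
\end{abstract}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article deals with the large-scale geometry of random planar maps whose vertices have heavy-tailed degrees. They arise as duals of maps with large faces. Fix $\alpha\in(3/2,2)$, and let $\M_n$ be a critical Boltzmann map with $n$ vertices in which the degree of a typical face has a tail of index $\alpha$; the precise assumption is \eqref{eq:hyp} below. Building on work of Le Gall and Miermont \cite{LGM}, Curien, Miermont and Riera \cite{CMR} proved that $\M_n$, with its graph distance $\dgr$ divided by $n^{1/(2\alpha)}$, converges to a random compact space $(\cS_\alpha,D^*)$ called the stable carpet. The large faces of the map survive as a countable family of disjoint loops, the faces of the carpet.

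These results rest on bijections with labelled trees, and no such bijection is known to encode the distance $d^\dagger$ of the dual map. The available tool is the peeling process, which reveals a map one face at a time \cite{Angel,Budd,Curien}. With it, Budd and Curien \cite{BC} found the growth exponent of the dual maps, and conjectured that they converge to a new family of compact spaces, the \emph{stable spheres}. The conjecture is recalled in the introduction of \cite{CMR}. The balls around a single point are now well understood \cite{BBCK,BCR}. However, an exploration started from one point does not determine the distance between two other points, and to our knowledge the convergence has remained open. For recent progress on the continuum side of the boundary case $\alpha=3/2$, which we do not consider, see \cite{KKMT}.

Our starting point is the work of Mourichoux and Riera \cite{MR}, who peel the Brownian half-plane by hulls of a small fixed radius. They show, as Curien and Le Gall \cite{CLG} did for maps, that the limiting boundary lengths and volumes are the same for all algorithms, and then study algorithms that trace curves. We keep these two ideas, exploration at a small radius and independence from the algorithm, and apply them to algorithms that grow metric balls. Informally, the exploration that we have in mind starts from a face of the carpet and repeats the following operations:
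\begin{itemize}
\item reveal the points within distance $\ve$ of the explored region;
\item add to the explored region all the faces that have been touched.
\end{itemize}
The number of rounds needed to go from a face $F$ to another face $F'$ is comparable to
\begin{equation}\label{eq:Deps}
D_\ve(F,F'):=\inf\sum_{i=1}^k\Big(1+\frac{D^*(G_{i-1},G_i)}{\ve}\Big),
\end{equation}
where the infimum is over all finite sequences of faces $F=G_0,\dots,G_k=F'$.

Our main result, Theorem \ref{th:main}, states that the limit
$$\Delta(F,F'):=\lim_{\ve\to0}\ve^{2\alpha-3}D_\ve(F,F')$$
exists in probability and defines a distance on the faces of the carpet, that the completion $\cS_\alpha^\dagger$ of this metric space is compact, and that for some constant $\mathsf a>0$,
$$\Big(\mathrm{Faces}(\M_n),\ \mathsf a\, n^{-(1-\frac{3}{2\alpha})}\,d^\dagger\Big)\xrightarrow[n\to\infty]{(d)}\big(\cS^\dagger_\alpha,\Delta\big)$$
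for the Gromov--Hausdorff topology, jointly with the convergence of $\M_n$ to the carpet. The law of the limit depends only on $\alpha$. The same space is the limit of first-passage percolation on the dual map, for i.i.d.\ edge lengths bounded away from $0$ and $\infty$.

The proof goes through a second result, Theorem \ref{th:comparison}. Call a distance \emph{peelable} if its balls can be discovered by a peeling algorithm. We show that any two peelable distances between two large faces are asymptotically proportional, uniformly over the choice of the distances. This applies to $d^\dagger$ and to the discrete version of $D_\ve$, and the latter converges by \cite{CMR}. Proportionality of primal and dual distances was proved for triangulations by Curien and Le Gall \cite{CLGfpp} and for quadrangulations by Leh\'ericy \cite{Leh}, by subadditivity and skeleton decompositions. Our argument is different and has two steps.
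\begin{itemize}
\item We grow balls from both faces and compute their overlap in two ways. This forces every peelable distance to grow at a constant speed, for a clock that depends only on the boundary length.
\item We write the square of the difference of two distances as a sum of two terms, whose expectations do not depend on the algorithm. Each term is small for one well-chosen algorithm.
\end{itemize}
The idea of growing explorations from both ends and exploiting the symmetry of the configuration in which they meet comes from Miller and Sheffield, who used it to construct the $\sqrt{8/3}$-Liouville quantum gravity metric \cite{MS}.

It is also conjectured that the limit is homeomorphic to the sphere and has Hausdorff dimension $2\alpha/(2\alpha-3)$. We do not prove these two properties, and we do not study the convergence of volume measures.

\subsubsection*{Organisation of this paper}

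Section \ref{sec:prelim} recalls the facts that we use on Boltzmann maps, peeling and the stable carpet. Peelable distances are introduced in Section \ref{sec:peelable} and compared in Section \ref{sec:comparison}. Section \ref{sec:faces} contains the estimates on large faces, and Theorem \ref{th:main} is proved in Section \ref{sec:limit}.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Curien} for background on Boltzmann maps and their peeling. The letters $c,C$ denote positive constants that may change from line to line, and $\asymp$ means equality up to such constants.

\subsection{Boltzmann maps and cylinders}

All maps are planar and bipartite, and $\ell(f)$ is half the degree of the face $f$. A \emph{disk} (resp.\ a \emph{cylinder}) is a map with one (resp.\ two) distinguished faces, called boundaries, each of which is rooted. Boundaries need not be simple or disjoint. Given an admissible and critical sequence $\mathbf q=(q_k)_{k\geq1}$, the weight of a map is $w=\prod_f q_{\ell(f)}$, where the product is over the faces that are not boundaries. Let $W^{(p)}$ and $W^{(p,p')}$ be the total weights of disks and cylinders with boundaries of half-degrees $p$ and $(p,p')$, with $W^{(0)}=1$.

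For $g\in[0,1]$, let $R(g)$ be the smallest nonnegative solution of $R=g+\sum_k\binom{2k-1}{k}q_kR^k$, and set $\mathsf c=4R(1)$. The formulas
$$\nu(k-1)=q_k\,\mathsf c^{k-1},\qquad \nu(-k)=2W^{(k-1)}\mathsf c^{-k},\qquad k\geq1,$$
define a probability measure on $\mathbb Z$ \cite{Budd}. We work in the setting of \cite{BC}: for some $\mathsf p>0$,
\begin{equation}\label{eq:hyp}
\nu(k)\sim \mathsf p\,k^{-2-\beta}\quad\text{as }k\to\infty,\qquad\text{where }\ \beta:=\alpha-\tfrac32\in(0,\tfrac12).
\end{equation}
Then $\nu$ is centred and $\nu(-k)\sim\mathsf p'k^{-2-\beta}$ for some $\mathsf p'>0$ \cite{BC}. Moreover, $\mathbf q$ is non-generic with exponent $\alpha$ in the sense of \cite{CMR}.

By a formula of Collet and Fusy \cite{CF}, the total weight of maps with $k\geq2$ rooted boundaries of half-degrees $p_1,\dots,p_k$, with an extra factor $g$ per vertex, is
\begin{equation}\label{eq:CF}
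\prod_{i=1}^kp_i\binom{2p_i}{p_i}\cdot\frac1s\,\frac{\mathrm d^{k-2}}{\mathrm dg^{k-2}}R(g)^s,\qquad s=p_1+\dots+p_k.
\end{equation}
In particular,
\begin{equation}\label{eq:H}
H(p,p'):=\mathsf c^{-p-p'}W^{(p,p')}=\frac{pp'}{p+p'}\,4^{-p-p'}\binom{2p}{p}\binom{2p'}{p'}\asymp\frac{\sqrt{pp'}}{p+p'}.
\end{equation}
Let $\P_{p,p'}$ be the law on cylinders proportional to $w$, and let $\P^n_{p,p'}$ be this law conditioned on having $n$ vertices. By \eqref{eq:CF}, the number of vertices under $\P_{p,p'}$ has law $\pi_{p+p'}$, where $\pi_s$ has generating function $(R(g)/R(1))^s$. The law $\pi_1$ is that of the number of leaves of a critical Galton--Watson tree, and $\pi_1(j)\sim Cj^{-1-1/\alpha}$ \cite{Kor}. Gnedenko's local limit theorem therefore gives
\begin{equation}\label{eq:LLT}
\sup_j\big|s^\alpha\pi_s(j)-\phi(j/s^\alpha)\big|\xrightarrow[s\to\infty]{}0,
\end{equation}
where $\phi$ is bounded, continuous, positive on $(0,\infty)$ and zero elsewhere.

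The map $\M_n$ is sampled proportionally to $w$ among rooted maps with $n$ vertices. We set $L_n=(\mathsf s n)^{1/\alpha}$, where $\mathsf s$ is the scaling constant of \cite[Theorem 1.1]{CMR}, and we often write $L$ for $L_n$. The number of edges of $\M_n$ is at least $n-1$, and is equivalent in probability to a constant times $n$ \cite{Kor,Mar}. Hence we change the law of $\M_n$ by $o(1)$ in total variation if we sample it instead among unrooted maps, proportionally to $w/|\mathrm{Aut}|$. We do so from now on. Rooted pointed maps with $n$ vertices have total weight $2R(1)\pi_1(n-1)$, so the normalising constant is $\mathcal Z_n\asymp n^{-3-1/\alpha}\asymp L^{-3\alpha-1}$.

A map with two marked faces is a cylinder. Thus, for every $\Phi\geq0$,
\begin{equation}\label{eq:Campbell}
\E\sum_{f\neq f'}\Phi(\M_n,f,f')=\sum_{p,p'\geq1}\mu_n(p,p')\,\E^n_{p,p'}[\Phi],\qquad
\mu_n(p,p')=\frac{\mathsf c^2\,\nu(p-1)\nu(p'-1)H(p,p')\,\pi_{p+p'}(n)}{4pp'\,\mathcal Z_n}.
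\end{equation}
For $p,p'\asymp L$ we have $\mu_n(p,p')\leq CL^{-2}$. By \eqref{eq:CF} with $k=3$, the analogous weight for three faces is at most $C\mathcal Z_n^{-1}(p_1p_2p_3)^{-\alpha-1}\,n\pi_s(n+1)/s\leq CL^{-3}$. Consequently, for every $K>1$,
\begin{equation}\label{eq:third}
\sup_n\E\Big[\big(\#\{f:\ell(f)\in[L/K,KL]\}\big)^3\Big]<\infty.
\end{equation}

Finally, we fix $\kappa\in(0,1]$ and give the edges of all our maps i.i.d.\ lengths $\omega_e\in[\kappa,1]$. We write $d^\omega$ for the distance between faces in which crossing the edge $e$ costs $\omega_e$. The choice $\omega\equiv1$ gives the dual graph distance $d^\dagger$.

\subsection{Peeling explorations of a cylinder}\label{sec:peeling}

Consider a cylinder with boundaries $\partial$ and $\partial'$. To peel an edge $e$ of $\partial$, we look at the face on its other side. There are three cases.
\begin{itemize}
\item This face is not a boundary. We delete $e$, which merges the face with $\partial$.
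\item This face is $\partial$. Then $e$ is a bridge. We delete it and discard the component that is not incident to $\partial'$, which is a disk.
\item This face is $\partial'$. We say that there is a \emph{contact}, and the exploration stops.
\end{itemize}
The \emph{history} records the degree of each new face, each discarded disk and its side, and the lengths of all removed edges. An \emph{algorithm} chooses the next edge as a function of the history. We write $\zeta$ for the number of steps before the contact, and $\uu_s$ for the unexplored cylinder after $s\leq\zeta$ steps. The history determines the explored map $\ee_s$, made of $\partial$, the discovered faces and the discarded disks. This map has one hole, and $\uu_0$ is recovered by gluing $\uu_s$ into it. Let $2P_s$ be the perimeter of the hole and $V_s$ the number of discarded vertices, and define the \emph{clock}
$$A_s:=\sum_{u=0}^s\frac1{P_u}.$$

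Let $\Q_p$ be the law of a history with $P_0=p$ and i.i.d.\ steps. A step discovers a face of half-degree $k$ with probability $\nu(k-1)$, and discards a Boltzmann disk of half-perimeter $j$ on a given side with probability $\nu(-j-1)/2$. Thus $P$ is a random walk with step law $\nu$. The history is killed at the first time $\theta$ when this walk is nonpositive, and we set $P_s=0$ for $s\geq\theta$ and $H(0,\cdot)=0$. We use $\Q_p$ for expectations too, and write $(\cF_s)$ for the filtration of the history. Since weights are multiplicative, we have the spatial Markov property \cite{Budd,Curien}: for any algorithm, any stopping time $\sigma$, any $\cF_\sigma$-measurable $\Phi\geq0$ and any $\Psi\geq0$,
\begin{equation}\label{eq:Markov}
\E_{p,p'}\big[\Phi\,\Psi(\uu_\sigma);\ \sigma\leq\zeta\big]=\Q_p\Big[\Phi\,\frac{H(P_\sigma,p')}{H(p,p')}\,\E_{P_\sigma,p'}[\Psi];\ \sigma<\theta\Big].
\end{equation}
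Gluing the peeled edge to one of the $2p'$ edges of $\partial'$ leaves a disk of half-perimeter $p+p'-1$, so that
\begin{equation}\label{eq:contact}
\P_{p,p'}(\zeta=0)=\frac{p'\,\nu(-p-p')}{H(p,p')}.
\end{equation}

We also use the following invariance principle \cite[Section 3]{BC}, \cite{Curien}, whose analogue for the Brownian half-plane is \cite[Proposition 5.1]{MR}. If $p/L\to x>0$, then under $\Q_p$,
\begin{equation}\label{eq:IP}
\big(L^{-1}P_{\lfloor tL^{1+\beta}\rfloor},\ L^{-\alpha}V_{\lfloor tL^{1+\beta}\rfloor}\big)_{t\geq0}\xrightarrow[L\to\infty]{(d)}(\Upsilon_t,\mathcal V_t)_{t\geq0}
\end{equation}
for the Skorokhod topology. The limit is a L\'evy process started from $(x,0)$, killed when the $(1+\beta)$-stable process $\Upsilon$ jumps below $0$.

By the \emph{macroscopic regime}, we mean any sequence of parameters along which $L\to\infty$ and $p,p'\asymp L$, with $\P$ standing either for $\P_{p,p'}$, or for $\P^n_{p,p'}$ with $L=L_n$. The algorithms, and later the distances, may vary along the sequence. Statements in this regime are therefore uniform in these choices. For $\Lambda>1$, set
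$$T_\Lambda:=\lceil\Lambda L^{1+\beta}\rceil\wedge\inf\{s:P_s\notin[L/\Lambda,\Lambda L]\}.$$

\begin{lemma}\label{lem:clock}
The following hold in the macroscopic regime.
\begin{itemize}
\item[\rm(i)] For every stopping time $\sigma$, we have $\P(\sigma\leq\zeta)\leq C\,\Q_p(\sigma<\theta)$.
\item[\rm(ii)] We have $\lim_{\Lambda\to\infty}\limsup\P(T_\Lambda\leq\zeta)=0$.
\item[\rm(iii)] If $(p/L,p'/L)$ converges, then $A_\zeta/L^\beta$ converges in law to a variable with values in $(0,\infty)$, whose law depends on the sequence only through the limit of $(p/L,p'/L)$ and the choice between $\P_{p,p'}$ and $\P^n_{p,p'}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:Markov},
\begin{equation}\label{eq:density}
\P^n_{p,p'}(\sigma\leq\zeta)=\Q_p\Big[\frac{H(P_\sigma,p')}{H(p,p')}\cdot\frac{\pi_{P_\sigma+p'}(n-V_\sigma)}{\pi_{p+p'}(n)};\ \sigma<\theta\Big],
\end{equation}
and the same holds for $\P_{p,p'}$ without the second ratio. This second ratio is bounded, by \eqref{eq:LLT}. The first is at most $C\min(P_\sigma/L,L/P_\sigma)^{1/2}$, by \eqref{eq:H}. This gives (i), as well as the bound $\P(T_\Lambda\leq\zeta)\leq C\Lambda^{-1/2}+C\,\Q_p(\theta>\Lambda L^{1+\beta})$. Point (ii) follows from \eqref{eq:IP}.

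On the event $\{\zeta<T_\Lambda\}$ we have $A_\zeta\leq2\Lambda^2L^\beta$, so $A_\zeta/L^\beta$ is tight. Fix $t>0$ and apply \eqref{eq:density} to the first time $\sigma$ such that $A_\sigma>tL^\beta$. The time at which $\int\mathrm du/\Upsilon_u$ reaches $t$ is predictable, hence almost surely not a jump time of $(\Upsilon,\mathcal V)$. Therefore $(\1_{\{\sigma<\theta\}},P_\sigma/L,V_\sigma/L^\alpha)$, with the last two coordinates set to zero when $\sigma\geq\theta$, converges in law. By \eqref{eq:H} and \eqref{eq:LLT}, the product of the two ratios is asymptotic to a bounded continuous function of $(P_\sigma/L,V_\sigma/L^\alpha)$, equal to $1$ at the starting point. So $\P(A_\zeta>tL^\beta)$ has a limit, and this limit tends to $1$ as $t\to0$.
\end{proof}

\subsection{The stable carpet}\label{sec:carpet}

Let $X$ be the normalised excursion of an $\alpha$-stable process with no negative jumps, and let $Z$ be the associated continuous label process of \cite{LGM,CMR}. For $s\leq t$ in $[0,1]$, write $s\sim t$ if $X_{s-}=X_t=\inf_{[s,t]}X$, and set
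$$\mathfrak z(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[0,s]\cup[t,1]}Z\Big).$$
Then $D^*$ is the largest pseudo-distance on $[0,1]$ that is bounded by $\mathfrak z$ and vanishes on pairs $s\sim t$. The carpet $\cS_\alpha$ is the quotient space, and $\Pi$ is the projection. Each jump time $t$ of $X$ defines a \emph{face}
\begin{equation}\label{eq:face}
\Pi\Big(\big\{u\geq t:\ X_u=\inf_{[t,u]}X\geq X_{t-}\big\}\Big).
\end{equation}
We list the faces as $F_1,F_2,\dots$ by decreasing size of the jumps. We use two results of \cite{CMR}. First, with the uniform measure on vertices and the image of Lebesgue measure,
\begin{equation}\label{eq:CMR}
\big(\M_n,\ L_n^{-1/2}\dgr\big)\xrightarrow[n\to\infty]{(d)}(\cS_\alpha,D^*)
\end{equation}
for the Gromov--Hausdorff--Prokhorov topology. Second, since $\alpha\geq3/2$, the faces $F_j$ are almost surely pairwise disjoint simple loops.

\section{Peelable distances}\label{sec:peelable}

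In this section we define the class of distances under study, and show that each of them grows proportionally to the clock $A$.

\subsection{Definition and examples}

\begin{definition}\label{def:peelable}
A \emph{peelable distance} is a nonnegative function $d$ on cylinders with edge lengths, invariant under re-rooting and under exchange of the boundaries, with the following properties.
\begin{itemize}
\item[(D1)] A peeling step never increases $d$, and $d\leq1$ if the two boundaries share an edge.
\item[(D2)] For every initial perimeter, we are given an algorithm and a function $r_s$ of the history, with $r_0=0$ and $0\leq r_{s+1}-r_s\leq1$, such that for every cylinder and every $s\leq\zeta$,
$$\big|d(\uu_0)-r_s-d(\uu_s)\big|\leq1.$$
\end{itemize}
We set $\rho_0=0$ and $\rho_s=r_s-r_{s-1}$ for $s\geq1$.
\end{definition}

Our first example is $d^\omega(\partial,\partial')$. The second is the discrete version of \eqref{eq:Deps}. For a real number $m\geq1$ and two distinct faces $f,f'$ of a map, set
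$$d^{(m)}(f,f'):=\min\sum_{i=1}^k\Big(1+\frac{\dgr(g_{i-1},g_i)}{m}\Big),$$
where the minimum is over sequences of faces $f=g_0,\dots,g_k=f'$, and $\dgr(g,g')$ is the graph distance between the vertex sets of $g$ and $g'$.

\begin{lemma}\label{lem:examples}
The functions $d^\omega(\partial,\partial')$ and $d^{(m)}(\partial,\partial')$ are peelable distances.
\end{lemma}

\begin{proof}
In both cases, the algorithm is that of Dijkstra.

Consider first $d^\omega$. Deleting an edge contracts the dual edge, and a shortest path never enters a discarded disk, so (D1) holds. Label each face of $\ee_s$ by its distance from $\partial$, using only removed edges. Let $r_s$ be the smallest label of a face adjacent to the hole, and peel an edge of such a face. Any label created or modified after time $s$ is at least $r_s+\kappa$, and a face discovered at the next step has label at most $r_s+1$. By induction, $r$ is nondecreasing and all faces adjacent to the hole have labels in $[r_s,r_s+1]$. This gives $r_{s+1}\leq r_s+1$ and $d^\omega(\uu_0)\leq r_s+1+d^\omega(\uu_s)$. Conversely, a dual path from $\partial$ to $\partial'$ has length at least $r_s$ before it first crosses an edge of the hole, and length at least $d^\omega(\uu_s)$ from its last such crossing onwards. This proves (D2).

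Next, $d^{(m)}$ is the distance in the graph whose nodes are the vertices and the faces, where the edges of the map have length $1/m$ and each face is joined to its vertices by edges of length $1/2$. A shortest path from $\partial$ to $\partial'$ visits a vertex of the boundary obtained after a peeling step. Restarting the path at its last such visit gives (D1). Label the vertices of $\ee_s$ by their distance from $\partial$ in the graph associated with $\ee_s$. Let $r_s+1/2$ be the smallest label on the hole, and peel an edge incident to a vertex with this label. New paths go through vertices of the hole, so $r$ is nondecreasing. The vertices of a new face have labels at most $r_s+3/2$. By induction, all labels on the hole lie in $[r_s+1/2,r_s+3/2]$. Cutting a path at its first and last visits to the hole, we find that $0\leq d^{(m)}(\uu_0)-r_s-d^{(m)}(\uu_s)\leq1$.
\end{proof}

\subsection{The speed of a peelable distance}

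The next proposition says that $P_s\rho_s$ is constant on average. It is important that the error term does not depend on the distance.

\begin{proposition}\label{prop:speed}
Let $d$ be a peelable distance. There exists $v=v(d)\in[0,\infty)$, called its \emph{speed}, such that for every $p\geq1$, $s\geq0$ and every bounded stopping time $T\leq\theta$, on the event $\{s<T\}$,
\begin{equation}\label{eq:speed}
\Big|\Q_p\Big[\sum_{u=s}^{T-1}(P_u\rho_u-v)\ \Big|\ \cF_s\Big]\Big|\leq P_s+10\,\Q_p[P_T\mid\cF_s].
\end{equation}
Moreover, $v(d^\omega)\geq\kappa/2$.
\end{proposition}

\begin{proof}
Given the history at time $s$, the continuation of the algorithm and the process $r_{s+\cdot}-r_s$ satisfy (D2) with the bound $2$ instead of $1$. Since $0\leq P_s\rho_s\leq P_s$, it is enough to find $v$ such that
\begin{equation}\label{eq:speed0}
\Big|\Q_p\Big[\sum_{s<T}(P_s\rho_s-v)\Big]\Big|\leq10\,\Q_p[P_T]
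\end{equation}
for every $p$, every exploration satisfying this weaker form of (D2), and every bounded stopping time $1\leq T\leq\theta$.

\medskip\noindent\textbf{Two explorations.}
Under $\P_{p,p'}$, we run this exploration from $\partial$, and the exploration given by (D2) from $\partial'$. Primes refer to the second one. Say that $(s,t)$ is \emph{compatible} if $\uu_0$ is obtained by gluing a cylinder between the explored maps $\ee_s$ and $\ee'_t$. Equivalently, $s\leq\zeta$ and the second exploration, run in $\uu_s$, makes no contact during its first $t$ steps. The same holds with the roles exchanged. For $s\leq\zeta$, let $t(s)$ be the largest $t$ such that $(s,t)$ is compatible, and define $s(t)$ symmetrically for $t\leq\zeta'$. At times $(s,t(s))$, the boundaries of the remaining cylinder share an edge. Setting $\delta=d(\uu_0)$ and applying (D2) twice and then (D1), we get
\begin{equation}\label{eq:meet}
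|r_s+r'_{t(s)}-\delta|\leq4,\qquad\text{and similarly}\qquad|r_{s(t)}+r'_t-\delta|\leq4.
\end{equation}

Let $\tau:=\inf\{t:|P'_t-p'|>\eta_{p'}p'\}$. Since $\nu$ is centred, the law of large numbers allows us to choose $\eta_{p'}\to0$ so slowly that $\Q_{p'}[\tau]/p'\to\infty$ as $p'\to\infty$. Consider
$$\Sigma:=\sum_{s\leq\zeta}\rho_s\1_{\{s<T,\ t(s)<\tau\}},\qquad\Sigma':=\sum_{t\leq\zeta'}\rho'_t\1_{\{t<\tau,\ s(t)<T\}}.$$
Both sums measure the overlap of two balls. Indeed, let $x=r_{(T-1)\wedge\zeta}$ and $x'=r'_{(\tau-1)\wedge\zeta'}$ be their radii. By \eqref{eq:meet}, an index $s\leq(T-1)\wedge\zeta$ contributes to $\Sigma$ if $r_s>\delta-x'+4$, and does not if $r_s<\delta-x'-4$. As $\rho_s\leq1$ and $x'\leq\delta+1$, this gives $|\Sigma-(x+x'-\delta)_+|\leq5$. The same bound holds for $\Sigma'$. Furthermore, both sums vanish if $T\leq\zeta$ and $t(T)\geq\tau$, because $(T,\tau)$ is then compatible. Hence
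\begin{equation}\label{eq:overlap}
\big|\E_{p,p'}[\Sigma]-\E_{p,p'}[\Sigma']\big|\leq10\,\P_{p,p'}(\zeta<T)+10\,\P_{p,p'}\big(T\leq\zeta,\ t(T)<\tau\big).
\end{equation}

\medskip\noindent\textbf{Computing the expectations.}
Write $\Q=\Q_p\otimes\Q_{p'}$ and $H=H(p,p')$. We apply \eqref{eq:Markov} to each exploration in turn, and then \eqref{eq:contact}. On the event $\{t(s)=t\}$, the two histories have density $P_s\,\nu(-P_s-P'_t)/H$ with respect to $\Q$. On the event $\{s(t)=s\}$, they have density $P'_t\,\nu(-P_s-P'_t)/H$. Therefore
\begin{align*}
H\,\E_{p,p'}[\Sigma]&=\Q\Big[\sum_{s<T}\sum_{t<\tau}P_s\rho_s\,\nu(-P_s-P'_t)\Big],\\
H\,\E_{p,p'}[\Sigma']&=\Q\Big[\sum_{s<T}\sum_{t<\tau}P'_t\rho'_t\,\nu(-P_s-P'_t)\Big],\\
H\,\P_{p,p'}(\zeta<T)&=\Q\Big[\sum_{s<T}p'\,\nu(-P_s-p')\Big],\\
H\,\P_{p,p'}\big(T\leq\zeta,\ t(T)<\tau\big)&=\Q\Big[\sum_{t<\tau}P_T\,\nu(-P_T-P'_t)\Big].
\end{align*}
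We divide these four quantities by $\nu(-p')\Q_{p'}[\tau]$ and let $p'\to\infty$. For $t<\tau$, the ratio $\nu(-k-P'_t)/\nu(-p')$ is bounded uniformly in $k\geq0$, and for fixed $k$ it tends to $1$ uniformly in $t$. By dominated convergence, the first quantity tends to $\Q_p[\sum_{s<T}P_s\rho_s]$, the third to $0$ and the fourth to $\Q_p[P_T]$. The second equals $(1+o(1))\,v_{p'}\Q_p[T]$, where
$$v_{p'}:=\Q_{p'}\Big[\sum_{t<\tau}P'_t\rho'_t\Big]\Big/\Q_{p'}[\tau].$$
Thus \eqref{eq:overlap} shows that $v_{p'}$ is bounded, and that any of its limit points $v$ satisfies \eqref{eq:speed0}. The sequence $v_{p'}$ depends neither on $p$, nor on $T$, nor on the first exploration, so the same $v$ works in all cases.

Finally, take $d=d^\omega$. From time $t$, and as long as $r'<r'_t+\kappa$, every step removes one of the $2P'_t$ edges that were on the hole at time $t$. So $r'$ increases by at least $\kappa$ within $2P'_t$ steps. Since $\Q_{p'}[\tau]/p'\to\infty$, we get $\liminf v_{p'}\geq\kappa/2$.
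\end{proof}

\subsection{A law of large numbers}

We now turn the estimate in mean \eqref{eq:speed} into a pathwise statement.

\begin{proposition}\label{prop:LLN}
In the macroscopic regime, let $d$ be a peelable distance with speed $v$, explored with its own algorithm, and set $N:=vL^\beta$. Then
$$\frac1{1+N}\,\max_{s\leq\zeta}\big|d(\uu_0)-d(\uu_s)-vA_s\big|$$
is tight, and it tends to $0$ in probability if $N\to\infty$. In particular, $d(\uu_0)/(1+N)$ is tight, and if $N\to\infty$ then $d(\uu_0)/N-A_\zeta/L^\beta\to0$ in probability.
\end{proposition}

\begin{proof}
By (D2) and Lemma \ref{lem:clock}, it suffices to prove the first two assertions under $\Q_p$ for the quantity $\max_{s<T}|r_s-vA_s|$, where $T=T_\Lambda$ and $\Lambda$ is large and fixed. Constants may depend on $\Lambda$.

Set $\xi_s=P_s\rho_s-v$ and $S_s=\sum_{u<s\wedge T}\xi_u$. We have $P_T\leq(\Lambda+1)L+\sum_{s\leq u<T}(P_{u+1}-P_u-L)_+$ on $\{s<T\}$, and each term of this sum has mean at most $CL^{-\beta}$. Hence $\Q_p[P_T\mid\cF_s]\leq CL$, and \eqref{eq:speed} yields
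\begin{equation}\label{eq:quasi}
\big|\Q_p[S_T-S_s\mid\cF_s]\big|\leq CL\qquad\text{for every }s\geq0.
\end{equation}
Since $|\xi_s|\leq\xi_s+2v$, it follows that
\begin{equation}\label{eq:variation}
\Q_p\Big[\sum_{s<T}|\xi_s|\Big]\leq CL+2v\,\Q_p[T]\leq CL(1+N).
\end{equation}
Now $S_T^2\leq2\sum_{s<T}\xi_s(S_T-S_s)$, and $\xi_s$ is $\cF_s$-measurable. The last two displays give $\Q_p[S_T^2]\leq CL^2(1+N)$. By \eqref{eq:quasi}, the process $S$ stays within $CL$ of the martingale $\Q_p[S_T\mid\cF_s]$, so Doob's inequality gives
\begin{equation}\label{eq:Doob}
\Q_p\big[\max_sS_s^2\big]\leq CL^2(1+N).
\end{equation}

For $s<T$ we have $r_s-vA_s=\sum_{u\leq s}\xi_u/P_u$. Fix $\eta>0$, and let $J$ be the least number of consecutive intervals covering $[0,T)$ on each of which $L/P_u$ varies by at most $\eta$. The variable $J$ is tight, by \eqref{eq:IP}. Replacing $L/P_u$ by a constant on each interval, we obtain
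$$\max_{s<T}|r_s-vA_s|\leq\frac{2\Lambda J}{L}\max_s|S_s|+\frac\eta L\sum_{s<T}|\xi_s|.$$
By \eqref{eq:Doob}, the first term divided by $\sqrt{1+N}$ is tight. By \eqref{eq:variation}, the second has mean at most $C\eta(1+N)$. As $\eta$ is arbitrary, the first two assertions follow. The last ones are obtained by taking $s=\zeta$, since $d(\uu_\zeta)\leq1$.
\end{proof}

\section{Comparison of two peelable distances}\label{sec:comparison}

Two peelable distances are explored by different algorithms, so Proposition \ref{prop:LLN} only tells us that they have asymptotically the same law after normalisation. The goal of this section is to show that they are close on the same map.

\begin{theorem}\label{th:comparison}
In the macroscopic regime, let $d_1,d_2$ be peelable distances with speeds $v_1,v_2$, and assume that $N_i:=v_iL^\beta\to\infty$ for $i=1,2$. Then
$$\frac{d_1(\uu_0)}{N_1}-\frac{d_2(\uu_0)}{N_2}\longrightarrow0\qquad\text{in probability.}$$
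\end{theorem}

\begin{proof}
For an arbitrary algorithm and $s\leq\zeta$, define
$$Y_i(s):=\exp\Big(-\frac{A_s}{L^\beta}-\frac{d_i(\uu_s)}{N_i}\Big),\qquad U_s:=Y_1(s)-Y_2(s).$$
By (D1), $Y_i$ is the product of two monotone sequences with values in $[0,1]$, so its total variation is at most $2$. Also by (D1), $|U_\zeta|\leq1/N_1+1/N_2$. We write
\begin{equation}\label{eq:square}
U_\zeta^2-U_0^2=I_1-I_2,\qquad\text{where }\ I_i:=\sum_{s<\zeta}(U_s+U_{s+1})\big(Y_i(s+1)-Y_i(s)\big).
\end{equation}

The key observation is that $\E[I_i]$ does not depend on the algorithm. Indeed, by \eqref{eq:Markov}, the law of $(P_u,V_u)_{u\leq s}$ on the event $\{s\leq\zeta\}$ is the same for all algorithms. Given the history, the cylinder $\uu_s$, re-rooted at the edge about to be peeled, has law $\P_{P_s,p'}$. Hence the law of $(A_s,V_s,\uu_s,\uu_{s+1})$ on $\{s<\zeta\}$, with cylinders considered up to re-rooting, is the same for all algorithms. This remains true under $\P^n_{p,p'}$, because the total number of vertices is a function of $(V_s,\uu_s)$. The $s$-th term of $I_i$ is a function of this vector, and the sum of the absolute values of the terms is at most $4$, which proves the claim.

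We can therefore compute $\E[I_i]$ with the algorithm of $d_i$. The sequence $U_s+U_{s+1}$ is bounded by $2$ and has total variation at most $8$. Summation by parts gives
$$|I_i|\leq10\max_{s\leq\zeta}|Y_i(s)-Y_i(0)|.$$
For this algorithm, the right-hand side tends to $0$ in probability by Proposition \ref{prop:LLN}, and it is bounded. So $\E[I_1]$ and $\E[I_2]$ both tend to $0$, and \eqref{eq:square} shows that $\E[U_0^2]\to0$. Since $A_0=1/p$ and the variables $d_i(\uu_0)/N_i$ are tight, the theorem follows.
\end{proof}

The following consequence, which is not needed in the sequel, concerns maps in the Brownian universality class.

\begin{corollary}
Replace \eqref{eq:hyp} by the assumption that $\mathbf q$ is critical and finitely supported. Under $\P_{p,p'}$, as $p\asymp p'\to\infty$, the ratio $d^\omega(\partial,\partial')/\dgr(\partial,\partial')$ converges in probability to a constant in $(0,\infty)$.
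\end{corollary}

\begin{proof}
Under $\P_{p,p'}$, the arguments so far use only that $\nu$ is centred, that $\nu(-k)\sim\mathsf p'k^{-2-\beta}$, that $\nu(k)\leq Ck^{-2-\beta}$, and the convergence of $P$ in \eqref{eq:IP}. These hold here with $\beta=1/2$ \cite{Budd,Curien}. For a large fixed $m$, we have $d^{(m)}(\partial,\partial')=1+\dgr(\partial,\partial')/m$. Slitting the cylinder along a shortest path between its boundaries produces a disk, so that for fixed $j$,
$$\P_{p,p'}\big(\dgr(\partial,\partial')=j\big)\leq4pp'\,W^{(p+p'+j)}/W^{(p,p')}=O(p^{-1/2}).$$
Thus $d^{(m)}(\partial,\partial')$ is not tight, and $v(d^{(m)})>0$ by Proposition \ref{prop:LLN}. We conclude with Theorem \ref{th:comparison}, Proposition \ref{prop:LLN} and Lemma \ref{lem:clock}(iii).
\end{proof}

\section{Estimates on the large faces}\label{sec:faces}

Theorem \ref{th:comparison} concerns distances between faces of macroscopic degree. We show here that these faces are dense in the dual map, and that the distances $d^{(m)}$ between them converge. Let $f_1,f_2,\dots$ be the faces of $\M_n$ by decreasing degree, with ties broken at random.

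\subsection{Convergence of the large faces}

We first extract from \cite{CMR} the convergence of the faces. The identification of the limit in the proof is Le Gall's re-rooting argument \cite{LG}.

\begin{proposition}\label{prop:faces}
Jointly with \eqref{eq:CMR}, the sequence $(\ell(f_j)/L)_{j\geq1}$ converges in law to a constant times the ranked jumps of $X$, and $L^{-1/2}\dgr(f_i,f_j)$ converges in law to $D^*(F_i,F_j)$, jointly for all $i,j$. Moreover, the diameter of $F_j$ tends to $0$ almost surely as $j\to\infty$, and for every $\eta>0$,
$$\lim_{J\to\infty}\limsup_{n\to\infty}\P\Big(\max_{j>J}\mathrm{diam}_{\dgr}(f_j)>\eta\sqrt L\Big)=0.$$
\end{proposition}

\begin{proof}
We use the coding of Janson and Stef\'ansson \cite{JS}, as presented by Marzouk \cite{Mar}. Once rooted and pointed at a uniform vertex, $\M_n$ is encoded by a labelled plane tree, with vertices $u_0,\dots,u_E$ in depth-first order. The leaves of the tree are the vertices of the map other than the pointed one, and their labels are distances to the latter, up to a shift. Let $x_i$ be the last leaf descending from $u_i$. An inner vertex with $k$ children corresponds to a face of half-degree $k$. The vertices $x_j$ associated with these children cut the contour of the face into $k$ arcs, and the length of each arc is at most $2$ plus the difference between the labels of its ends.

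By \cite{Mar}, the rescaled \L ukasiewicz path and label process converge jointly to $(X,Z)$, the leaves are asymptotically equidistributed in depth-first order, and $d_n(s,t):=L^{-1/2}\dgr(x_{\lfloor Es\rfloor},x_{\lfloor Et\rfloor})$ is bounded by the discrete version of $\mathfrak z$, up to $o(1)$. Along a subsequence, and by Skorokhod's representation, we may assume that these convergences are almost sure and that $d_n$ converges uniformly to a continuous pseudo-distance $D\leq\mathfrak z$.

If $u_j$ is the last descendant of $u_i$, then $x_i=x_j$. Hence $D(s,t)=0$ whenever $s$ is a jump time of $X$ and $t$ is the first return of $X$ to the level $X_{s-}$. Every pair $s\sim t$ is obtained from such pairs by limits and transitivity, so $D\leq D^*$. If $U,U'$ are independent and uniform on $[0,1]$, then $D(U,U')$ is the limit in law of the rescaled distance between two uniform vertices. By \eqref{eq:CMR}, it has the law of $D^*(U,U')$. Thus $D=D^*$.

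If $u_j$ and $u_{j'}$ are consecutive siblings, then $x_j=x_{j'-1}$. If they are the last and the first child of a vertex, this identity holds as well. So all the arcs above have length $o(\sqrt L)$, uniformly, and we may replace each face by the set of vertices associated with its children. These children are visited when the \L ukasiewicz path attains its successive minima after the corresponding jump. For the $j$-th largest jump, the rescaled set of these times converges to the set in \eqref{eq:face}. Therefore $f_j$ converges to $F_j$ in the Hausdorff sense, which proves the first assertions.

For the last ones, it suffices to rule out a sequence of faces with degrees $o(L)$ and diameters at least $\eta\sqrt L$. Along a subsequence, the rescaled visit times of their children converge to a compact set $\mathcal C\subset[0,1]$. Since the arcs have length $o(\sqrt L)$, the set $\Pi(\mathcal C)$ is connected. Its diameter is at least $\eta$, so $\mathcal C$ is infinite. Since the degrees are $o(L)$, there is a level $h$ such that $X\geq h$ on $(\min\mathcal C,\max\mathcal C)$, and $X_{t-}=h$ for every $t\in\mathcal C$ in this interval. Almost surely this does not happen, because the infima of $X$ on disjoint intervals with rational endpoints are distinct.
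\end{proof}

\begin{corollary}\label{cor:hop}
Fix $\ve>0$, and let $n\to\infty$ and $m/\sqrt{L_n}\to\ve$. Then $d^{(m)}(f_i,f_j)$ converges in law to $D_\ve(F_i,F_j)$, jointly for all $i\neq j$, for finitely many values of $\ve$, and with the convergences of Proposition \ref{prop:faces}. Moreover, $D_\ve(F_1,F_2)\to\infty$ almost surely as $\ve\to0$.
\end{corollary}

\begin{proof}
Removing from a sequence an intermediate face of diameter at most $m$ does not increase its cost. By Proposition \ref{prop:faces}, with probability close to $1$ when $J$ is large, $d^{(m)}(f_i,f_j)$ can thus be computed using only $f_1,\dots,f_J$. The same is true of $D_\ve(F_i,F_j)$, and the convergence follows.

Suppose that $D_\ve(F_1,F_2)$, which increases as $\ve$ decreases, stays bounded. Then $F_1$ and $F_2$ are joined by sequences of a bounded number of faces, with gaps $O(\ve)$. Along a subsequence, each term of these sequences is either constant or converges to a point. We obtain a finite chain of faces and points from $F_1$ to $F_2$ in which consecutive terms intersect. Two distinct faces must then intersect, a contradiction.
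\end{proof}

\subsection{Density of the large faces in the dual map}

The goal of this section is to prove the following proposition.

\begin{proposition}\label{prop:dense}
For every $\eta>0$,
$$\lim_{J\to\infty}\limsup_{n\to\infty}\P\Big(\max_f\,\min_{j\leq J}d^\dagger(f,f_j)>\eta L^\beta\Big)=0.$$
\end{proposition}

We start by showing that an exploration quickly finds a large face.

\begin{lemma}\label{lem:tail}
Explore a cylinder with the algorithm of $d^\dagger$. For $\ell\geq1$ and $\lambda>0$, let $\sigma$ be the first time $s$ at which $r_s\geq\lambda\ell^\beta$ and no step has yet discovered a face of half-degree at least $2\ell$. Then $\P_{p,p'}(\sigma\leq\zeta)\leq Ce^{-c\lambda}$, where $c$ and $C$ depend only on $\mathbf q$.
\end{lemma}

\begin{proof}
Let $\varsigma$ be the minimum of $\zeta$ and of the first time at which such a face has been discovered. We show that $\E_{p,p'}[r_\varsigma-r_s\mid\cF_s]\leq C\ell^\beta$ on $\{s\leq\varsigma\}$, whatever the history. Since $r$ has increments at most $1$, the lemma then follows by iterating Markov's inequality. All expectations below are conditional on $\cF_s$ and count times after $s$. We use that $H(k,p')\asymp H(k',p')$ when $k\asymp k'$, uniformly in $p'$, by \eqref{eq:H}.

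First, for $x\geq1$, the expected number of times at which $P\in[x/2,4x]$ is at most $Cx^{1+\beta}$. Indeed, by \eqref{eq:Markov} we may start from the first such time and compute under $\Q$, for which each such time is followed by killing with probability at least $cx^{-1-\beta}$. Second, when $P\geq\ell/2$, the next step discovers a face of half-degree in $[2\ell,C\ell]$ with probability at least $c\ell^{-1-\beta}$. So the expected number of times before $\varsigma$ at which $P\geq\ell/2$ is at most $C\ell^{1+\beta}$.

Call \emph{layer} a maximal interval of time on which $r$ is constant. At the beginning of a layer, all the faces adjacent to the hole have the same label, and the layer lasts until all the edges of the hole have been removed. There is $c_1>0$ such that a layer that begins with half-perimeter $y$ contains, with conditional probability at least $c_1$, at least $c_1y$ times at which $P\in[y/2,2y]$. For bounded $y$, its first time suffices. For large $y$, consider the event that the next $\lceil c_1y\rceil$ increments of $P$ have absolute values summing to at most $y/4$. If $c_1$ is small, this event has probability at least $1/2$ under $\Q$, hence probability bounded below under $\P_{y,p'}$. On it, at most $y/2+\lceil c_1y\rceil<2y$ edges of the hole are removed, which proves the claim.

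Combining these facts, the expected number of layers that begin with half-perimeter in $[x,2x)$ is at most $Cx^\beta$. As $\beta>0$, the sum over dyadic $x\leq\ell$ is at most $C\ell^\beta$. Likewise, since at most one layer is interrupted by $\varsigma$, the expected number of layers that begin before $\varsigma$ with half-perimeter at least $\ell$ is at most $C\ell^\beta$. This gives the required bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
By Proposition \ref{prop:faces}, we may fix $K$ large and work on the event that $\ell(f_1)\in[L/K,KL]$. Let $\chi<1/(2K)$. Say that a face $f$ with $\ell(f)=\ell\leq\chi L$ is \emph{bad} if there is no face of half-degree at least $2\ell$ within dual distance $(L\ell)^{\beta/2}+1$ of $f$.

Let $f$ be bad and let $f'$ have half-degree $p'\in[L/K,KL]$. Explore the cylinder with boundaries $(f,f')$. The face seen at the step following time $s$ is at distance at most $r_s+1$ from $f$. Hence $\sigma\leq\zeta$ in the notation of Lemma \ref{lem:tail}, with $\lambda=(L/\ell)^{\beta/2}$. By \eqref{eq:Markov} and \eqref{eq:LLT}, given this event, the probability under $\P_{\ell,p'}$ that the cylinder has $n$ vertices is at most $CL^{-\alpha}$. By \eqref{eq:Campbell} and \eqref{eq:H}, the expected number of such pairs $(f,f')$ is thus at most
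$$C\sum_{\ell\leq\chi L}L\cdot\frac{\ell^{-\alpha-1/2}\,L^{-\alpha-1/2}\,\sqrt{\ell/L}}{\ell\,L\,L^{-3\alpha-1}}\;L^{-\alpha}e^{-c(L/\ell)^{\beta/2}}=C\sum_{\ell\leq\chi L}\frac1\ell\Big(\frac L\ell\Big)^\alpha e^{-c(L/\ell)^{\beta/2}}.$$
This tends to $0$ as $\chi\to0$, uniformly in $n$.

If there is no bad face, then from any face we can move repeatedly to a face whose degree is at least twice as large, until the half-degree exceeds $\chi L$. The total distance travelled is at most
$$\sum_{j\geq0}2\,(L\cdot2^{-j}\chi L)^{\beta/2}\leq C\chi^{\beta/2}L^\beta.$$
We choose $\chi$ small, and then $J$ so large that $\ell(f_J)\leq\chi L$ with probability close to $1$.
\end{proof}

\section{Scaling limit of the dual maps}\label{sec:limit}

We now have all the ingredients for our main result. Recall that $2\beta=2\alpha-3$, and that $L_n^\beta$ is a constant multiple of $n^{1-3/(2\alpha)}$.

\begin{theorem}\label{th:main}
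Let $\alpha\in(3/2,2)$ and assume \eqref{eq:hyp}.
\begin{itemize}
\item[\rm(i)] For all $i\neq j$, the variable $\ve^{2\alpha-3}D_\ve(F_i,F_j)$ converges in probability as $\ve\to0$ to a limit $\Delta(F_i,F_j)\in(0,\infty)$. Almost surely, $\Delta$ is a distance on the set of faces of $\cS_\alpha$, and the completion $(\cS^\dagger_\alpha,\Delta)$ of this space is compact.
\item[\rm(ii)] There is a constant $\mathsf a^\omega\in(0,\infty)$, depending only on $\mathbf q$ and on the law of the edge lengths, such that
$$\Big(\mathrm{Faces}(\M_n),\ \mathsf a^\omega\,n^{-(1-\frac3{2\alpha})}\,d^\omega\Big)\xrightarrow[n\to\infty]{(d)}\big(\cS^\dagger_\alpha,\Delta\big)$$
for the Gromov--Hausdorff topology, jointly with \eqref{eq:CMR}. This holds in particular for $d^\dagger$, with a constant $\mathsf a^\dagger$.
\item[\rm(iii)] We have $n^{-(1-\frac3{2\alpha})}\max_{f,f'}\big|\mathsf a^\omega d^\omega(f,f')-\mathsf a^\dagger d^\dagger(f,f')\big|\to0$ in probability.
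\end{itemize}
\end{theorem}

We will repeatedly transfer estimates from cylinders to $\M_n$ as follows. For fixed $i\neq j$, the half-degrees of $f_i$ and $f_j$ lie in $[L/K,KL]$ with probability close to $1$ when $K$ is large, by Proposition \ref{prop:faces}. By \eqref{eq:Campbell} and \eqref{eq:third}, an event whose probability under $\P^n_{p,p'}$ is small uniformly over $p,p'$ in this range is then also unlikely for $(\M_n,f_i,f_j)$.

It remains to understand the speed of $d^{(m)}$.

\begin{lemma}\label{lem:gamma}
The quantity $\gamma(m):=m^{2\beta}\,v(d^{(m)})$ converges as $m\to\infty$ to a constant $\gamma\in(0,\infty)$.
\end{lemma}

\begin{proof}
Let $m_k\to\infty$ be such that $\gamma(m_k)\to\gamma\in[0,\infty]$. For each $\ve>0$, we can choose $n_k$ such that $m_k/\sqrt{L_{n_k}}\to\ve$. Along this sequence, Corollary \ref{cor:hop} applies, and the parameter of Proposition \ref{prop:LLN} satisfies
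\begin{equation}\label{eq:N}
N=\gamma(m_k)\,(L/m_k^2)^\beta\longrightarrow\gamma\,\ve^{-2\beta}.
\end{equation}
If $\gamma=0$, the uniform tightness in Proposition \ref{prop:LLN} shows that the family $(D_\ve(F_1,F_2))_{\ve>0}$ is tight, contradicting Corollary \ref{cor:hop}. If $\gamma=\infty$, Proposition \ref{prop:LLN} and Lemma \ref{lem:clock}(iii) show that $d^{(m_k)}(f_1,f_2)\to\infty$ in probability, whereas $D_\ve(F_1,F_2)$ is finite. So $\gamma\in(0,\infty)$.

To see that $\gamma$ does not depend on the sequence, fix a continuous function $\psi\geq0$ with compact support in $(0,\infty)$, positive on a large interval. Sample $\M_n$ together with two distinct faces $f,f'$, biasing by $\psi(\ell(f)/L)\,\psi(\ell(f')/L)$. By \eqref{eq:third}, the sum of these weights over all pairs is uniformly integrable. By Proposition \ref{prop:faces} and Corollary \ref{cor:hop}, under the biased law, the pair $(\ell(f)/L,\ell(f')/L)$ converges in distribution, and so does $d^{(m)}(f,f')$ when $m/\sqrt L\to\ve$. Call $\widehat D_\ve$ the limit of the latter. By \eqref{eq:Campbell}, the biased law is a mixture of the laws $\P^n_{p,p'}$, so Lemma \ref{lem:clock}(iii) shows that $A_\zeta/L^\beta$ converges in distribution to a variable $\widehat A\in(0,\infty)$. Neither $\widehat D_\ve$ nor $\widehat A$ depends on the sequence $(m_k)$. By \eqref{eq:N} and Proposition \ref{prop:LLN},
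$$\ve^{2\beta}\widehat D_\ve\xrightarrow[\ve\to0]{(d)}\gamma\,\widehat A,$$
and this determines $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Set
$$\Delta_n:=\frac{\gamma}{v(d^\omega)\,L^\beta}\;d^\omega,$$
which is well defined by Proposition \ref{prop:speed} and has the form announced in (ii). We apply Theorem \ref{th:comparison} with $d_1=d^\omega$ and $d_2=d^{(m)}$, where $m=\ve\sqrt L$. As $n\to\infty$, we have $N_1\to\infty$, while $N_2\to\gamma\ve^{-2\beta}$ by Lemma \ref{lem:gamma}. The latter is large when $\ve$ is small, and the theorem is uniform over the distances. We deduce that for all $i\neq j$ and $\eta>0$,
\begin{equation}\label{eq:approx}
\lim_{\ve\to0}\limsup_{n\to\infty}\P\Big(\big|\Delta_n(f_i,f_j)-\ve^{2\beta}d^{(\ve\sqrt L)}(f_i,f_j)\big|>\eta\Big)=0.
\end{equation}
Using \eqref{eq:approx} for two values of $\ve$, together with Corollary \ref{cor:hop}, we see that $\ve^{2\beta}D_\ve(F_i,F_j)$ is Cauchy in probability as $\ve\to0$. Let $\Delta(F_i,F_j)$ be its limit. Then \eqref{eq:approx} and Corollary \ref{cor:hop} give
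\begin{equation}\label{eq:fdd}
\big(\Delta_n(f_i,f_j)\big)_{i,j\geq1}\xrightarrow[n\to\infty]{(d)}\big(\Delta(F_i,F_j)\big)_{i,j\geq1}
\end{equation}
in the sense of finite-dimensional marginals, jointly with \eqref{eq:CMR}. In particular $\Delta$ is a pseudo-distance. It is positive off the diagonal, by Proposition \ref{prop:LLN} and Lemma \ref{lem:clock}(iii).

Since $d^\omega\leq d^\dagger$, Proposition \ref{prop:dense} shows that for every $\eta>0$,
\begin{equation}\label{eq:net}
\lim_{J\to\infty}\limsup_{n\to\infty}\P\Big(\max_f\min_{j\leq J}\Delta_n(f,f_j)>\eta\Big)=0.
\end{equation}
Passing to the limit with \eqref{eq:fdd}, we find that $\sup_i\min_{j\leq J}\Delta(F_i,F_j)$ tends to $0$ in probability as $J\to\infty$, hence almost surely by monotonicity. The set of faces is therefore totally bounded for $\Delta$, which completes the proof of (i).

By \eqref{eq:fdd}, the finite space $(\{f_1,\dots,f_J\},\Delta_n)$ converges in law to $(\{F_1,\dots,F_J\},\Delta)$ for each $J$. As $J\to\infty$, these two spaces approximate $(\mathrm{Faces}(\M_n),\Delta_n)$ and $(\cS_\alpha^\dagger,\Delta)$ in the Gromov--Hausdorff sense, uniformly in $n$ large, by \eqref{eq:net}. This proves (ii). Finally, \eqref{eq:approx} holds for both $d^\omega$ and $d^\dagger$, with the same approximation $\ve^{2\beta}d^{(\ve\sqrt L)}$. Together with \eqref{eq:net}, this gives (iii).
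\end{proof}

\end{document}
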